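# Generators for Symbolic Powers of the Ideal of Eighteen General Points of $\mathbf P^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** In characteristic zero, every symbolic power of the ideal of 18 general points of the plane has the expected Hilbert function and the maximal rank property. This determines its minimal free resolution and proves Harbourne's conjecture for 18 points.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $0$ and let $R=k[x_0,x_1,x_2]$. A homogeneous ideal $I\subset R$ has multiplication maps $\mu_d:I_d\otimes R_1\to I_{d+1}$, and the cokernel of $\mu_d$ counts the minimal generators of degree $d+1$. One says that $I$ has the *maximal rank property* if every $\mu_d$ is injective or surjective. The Hilbert function then determines the number of generators in each degree.

Write $I(m;r)$ for the ideal of forms vanishing to order at least $m$ at $r$ general points of $\mathbf P^2$. This is the $m$-th symbolic power of the ideal of the points. Harbourne [H] found its generators for $r\le 9$ and proposed the following.

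**Conjecture 1.1:** *For $r>9$ and $m>0$, the ideal $I(m;r)$ has the maximal rank property.*

This is known for $m\le3$ ([GM], [I], [GI]), for even squares $r$ when $m$ is not too small [HHF], and for further special pairs $(m,r)$ [HR]. Nagata's conjecture, recently proved in [O], gives the asymptotic initial degree of $I(m;r)$, but not its Hilbert function or its generators. We know of no published result covering all $m$ for a nonsquare $r>9$. We prove one.

**Theorem 1.2:** *Let $m>0$ and $I=I(m;18)$. Then*
$$\dim I_d=\max\Big\{0,\binom{d+2}{2}-9m(m+1)\Big\}$$
*for all $d\ge0$, and $I$ has the maximal rank property.*

Let $\alpha$ be the initial degree of $I$, and put $h=\dim I_\alpha$ and $\beta=\alpha+2-2h$. The theorem shows that $I$ is $(\alpha+1)$-regular, with minimal free resolution
$$0\to R[-\alpha-2]^{\alpha+1-h}\oplus R[-\alpha-1]^{\max(0,-\beta)}\to R[-\alpha-1]^{\max(0,\beta)}\oplus R[-\alpha]^{h}\to I\to0 .$$
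For example, when $m=152$ the map $\mu_{646}$ is given by a square matrix, which the theorem shows to be invertible, and we obtain
$$0\to R[-648]^{323}\to R[-646]^{324}\to I\to 0 .$$

Theorem 1.2 falls short of Conjecture 1.1, since it treats only one value of $r$. Remark 3.6 explains where that value is used.

Several ingredients come from earlier work. Colliding four fat points goes back to Evain [E], and the accompanying transversality argument is that of Ciliberto and Miranda [CM]. Lemma 3.2 is an explicit form of Hacking's relation between the tangent bundle of $\mathbf P^2$ and $\mathbf P(1,1,4)$ [Ha]. Counting monomials along parallel lines is a method of Dumnicki [D]. Degenerating an elliptic curve so that its theta functions become the monomials of a sheared triangle is the idea of [O]; see also [T].

The new step is Lemma 3.4. It degenerates a binodal curve on $\mathbf P(1,1,4)$ so as to produce two polygons with the same irrational shear. The rounding errors in these polygons are small enough for two collisions to absorb, which gives exact ranks in place of asymptotic ones.

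Section 2 collects three specialization lemmas. Section 3 reduces Theorem 1.2 to a statement about weighted polynomials and proves that statement.

## 2. Background on Surfaces

Fix $m>0$. Let $V$ be a finite dimensional space of rational functions, or of pairs of rational functions, on an irreducible surface. We write $N(V,s)$ for the dimension of the subspace vanishing to order $m$ at $s$ general points, and put $\operatorname{rk}(V,s)=\dim V-N(V,s)$. The latter is the rank of a matrix of derivatives. It is unchanged by extending the field, and it cannot increase when the points or $V$ are specialized.

We use the following consequence of the nonvanishing of Wronskians in characteristic $0$:

(W) *On a space $T$ of rational functions on a curve, vanishing to order $j$ at $s$ general points imposes $\min(sj,\dim T)$ conditions.*

**Lemma 2.1:** *Let $V$ be a space of polynomials, or of pairs of polynomials, in two variables. Let $F$ be an irreducible polynomial defining a curve $C$. Let $G_t$ consist of the restrictions to $C$ of the quotients $f/F^t$, for $f\in V$ divisible by $F^t$. Regard $\operatorname{gr}V=\bigoplus_t G_tu^t$ as a space on $C\times\mathbf A^1$. Then $\dim\operatorname{gr}V=\dim V$ and $\operatorname{rk}(V,s)\ge\operatorname{rk}(\operatorname{gr}V,s)$.*

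**Proof:** Choose a basis of $V$, with elements $F^tg$, adapted to the filtration by powers of $F$. Near general points of $C$ take local coordinates $(x,F)$ and put $F=\epsilon u$. Then $\epsilon^{-t}F^tg=u^tg(x,\epsilon u)$ specializes to $u^tg|_C$ at $\epsilon=0$. Evaluate derivatives at points with fixed general coordinates $(x,u)$. ♦

**Lemma 2.2:** *Let $V$ be a space of polynomials in two variables, and let $V_j$ be the subspace having multiplicity at least $j$ at a given point $q$. Then*
$$N(V,4)\le\max\{\dim V_{2m}-m,\ \dim V_{2m+1}\}.$$

**Proof:** Take linear coordinates $\xi,\eta$ centered at $q$. For $\epsilon\ne0$ the ideal $(\xi^2-\epsilon^2,\eta^2-\epsilon^2)^m$ defines four points of multiplicity $m$. These ideals form a flat family, since $k[\xi,\eta]$ is free over $k[\xi^2,\eta^2]$. So $N(V,4)$ is at most the dimension of the space of $f\in V_{2m}$ whose part of degree $2m$ lies in $\operatorname{Sym}^m\langle\xi^2,\eta^2\rangle$.

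As $\eta$ tends to $\xi$, this last space tends to the space of forms of degree $2m$ divisible by $\xi^m$. For general $\xi$, (W) shows that divisibility by $\xi^m$ imposes $\min(m,\dim V_{2m}/V_{2m+1})$ conditions. ♦

For a finite set $S\subset\mathbf Z^2$, let $\langle S\rangle$ be the span of the monomials $Z^xU^t$ with $(x,t)\in S$. A *column* of $S$ is the set of its points with a given $x$. The ranks $\operatorname{rk}(\langle S\rangle,s)$ are unchanged by translations and unimodular shears of $S$. We may therefore let $x$ range over any coset of $\mathbf Z$ in $\mathbf R$.

**Lemma 2.3:** *Let $\rho_i$ be the number of columns of $S$ having more than $i$ points. Then*
$$\operatorname{rk}(\langle S\rangle,s)\ge\sum_{i=0}^{m-1}\min\{\rho_i,\ s(m-i)\}.$$
*Equivalently, $N(\langle S\rangle,s)\le\sum_{i\ge0}\max\{0,\ \rho_i-s\max(m-i,0)\}$.*

**Proof:** Put the points on the line $U=1$ and write $f=\sum_i(U-1)^if_i(Z)$. The conditions say that $f_i$ vanishes to order $m-i$ at each of the $s$ points.

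By Vandermonde, the span of $c$ distinct powers of $U$ has vanishing orders $0,\dots,c-1$ at $U=1$. Hence the $i$-th graded piece of $\langle S\rangle$ along this line has dimension $\rho_i$. The matrix of conditions is block triangular, and (W) gives the ranks of its diagonal blocks. The second form follows from $|S|=\sum\rho_i$. ♦

## 3. Main Results

Put $\ell=9m(m+1)$, the length of 18 points of multiplicity $m$. Let $A_e$ be the span of the monomials $x^iy^j$ with $i,j\ge0$ and $i+4j\le e$. When $e=4J+1$, let $A'_e\subset A_e$ be obtained by omitting $y^J$ and $xy^J$.

**Theorem 3.1:** *Let $B=A_e$, or let $B=A'_e$ with $\dim A'_e\ge\ell$. Then $N(B,18)=\max\{0,\dim B-\ell\}$.*

We first derive Theorem 1.2 from this. Sections 3.2 to 3.4 then prove Theorem 3.1.

### 3.1. From the Plane to Weighted Polynomials

Set $x_0=1$, $x=x_1$ and $y=x_2-x^2$, so that $R_d$ becomes the space of polynomials of degree at most $d$ in $x_1,x_2$. Put
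$$M_d=\{(f_1,f_2)\in R_d^2:\ x_1f_1+x_2f_2\in R_d\}.$$
This is the kernel of $R_d\otimes R_1\to R_{d+1}$, so it has dimension $d(d+2)$. For $I=I(m;18)$ we have $\dim\ker\mu_d=N(M_d,18)$.

**Lemma 3.2:** *Apply Lemma 2.1 with $F=y$, writing $y$ again for $u$, and describe pairs by their components $(f_1+xf_2,f_2)$. Let $e=2d-1$. Then:*

*(a) $\operatorname{gr}R_d=A_{2d}$;*

*(b) if $d$ is even, $\operatorname{gr}M_d=A_e^2$;*

*(c) if $d$ is odd, $(A'_e)^2\subset\operatorname{gr}M_d\subset A_e^2$.*

**Proof:** The elements of $R_d$ and $M_d$ divisible by $y^t$ form $y^tR_{d-2t}$ and $y^tM_{d-2t}$. The restriction of $R_n$ to $y=0$ consists of all polynomials in $x$ of degree at most $2n$. This gives (a).

If $(f_1,f_2)\in M_n$, then on $y=0$ both $f_1$ and $x(f_1+xf_2)$ have degree at most $2n$. So both of the new components have degree at most $2n-1$. Such pairs form a space of dimension $4n$. This equals $\dim M_n-\dim M_{n-2}$ for every $n\ge0$ other than $n=1$, which gives (b) and (c). ♦

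**Proof of Theorem 1.2:** The Hilbert function follows from Lemma 2.1, Lemma 3.2(a) and Theorem 3.1. We claim that
$$\dim\ker\mu_d=\max\{0,\ d(d+2)-2\ell\}.$$
The right side is clearly a lower bound. For even $d$, equality follows from Lemma 3.2(b).

For odd $d$, both $\dim A_e=(d+1)^2/2$ and $\ell$ are even. If $\dim A_e\le\ell$, the kernel vanishes. Otherwise $\dim A'_e\ge\ell$, and the points impose $2\ell$ independent conditions already on $(A'_e)^2$. This proves the claim.

If $\ker\mu_d\ne0$, then $I_d\neq0$, and the image of $\mu_d$ has dimension
$$3\Big(\binom{d+2}2-\ell\Big)-d(d+2)+2\ell=\binom{d+3}2-\ell=\dim I_{d+1}.$$
So $\mu_d$ is surjective. By regularity only finitely many $d$ matter, so one open set of configurations serves for all $d$. ♦

### 3.2. Two Collisions and a Binodal Curve

Theorem 3.1 is immediate for $m=1$, so assume $m\ge2$. Put $\chi=\dim B-\ell$ and $g=\max(\chi,0)$. Let $B(\nu)\subset B$ be the subspace having multiplicity at least $\nu$ at $q_1=(0,0)$ and at $q_2=(1,0)$. We will prove
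$$N(B(2m),10)\le g+2m,\qquad N(B(2m+1),10)\le g.\tag{1}$$

These bounds imply Theorem 3.1, as follows. Fix ten general points, and let $V\subset B$ be the subspace vanishing to order $m$ at them. Let $d_{ij}$ be the dimension of the subspace of $V$ having multiplicities at least $2m+i$ at $q_1$ and $2m+j$ at $q_2$. The symmetry $x\mapsto1-x$ gives $d_{10}=d_{01}$. Also $d_{10}+d_{01}\le d_{00}+d_{11}$. Thus (1) gives
$$d_{00}\le g+2m,\qquad d_{10}=d_{01}\le g+m,\qquad d_{11}\le g.$$

Impose four more general points and apply Lemma 2.2 at $q_1$. The resulting subspaces having multiplicity at least $2m$ and $2m+1$ at $q_2$ have dimensions at most $g+m$ and $g$. Lemma 2.2 at $q_2$ now gives $N(B,18)\le g$. The opposite inequality is trivial.

To prove (1) we pass to an elliptic curve. For a divisor $D$, let $L(D)$ be the space of functions $f$ with $\operatorname{div}f+D\ge0$. For $\delta\in\{0,4\}$ put
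$$n_t=\min\{2e-\delta-16t,\ \ 2e-4\nu-8t\}.$$
Given an elliptic curve $E$ with origin $o$, and an integer $t_0\ge0$, define two spaces on $E\times\mathbf A^1$:
$$W^+=\bigoplus_{t\ge0}L(n_to)\,u^t\quad(\delta=0),\qquad W^-=\bigoplus_{t=0}^{t_0}L(n_to)\,u^t\quad(\delta=4).$$

**Lemma 3.3:** *For any $E$ we have $N(B(\nu),10)\le N(W^+,10)$. We also have $\operatorname{rk}(B(\nu),10)\ge\operatorname{rk}(W^-,10)$, provided that $8t_0\le e-9$ in case $B=A'_e$.*

**Proof:** Choose general divisors $D_\infty,D_0,D_1$ in the pencil $|2o|$. Write $E$ as $y'^2=f(x)$, with $f$ a quartic, so that these divisors are the fibers over $x=\infty,0,1$. Put $\pi=x(x-1)$, $y=\pi y'$ and $F=y^2-\pi^2f$. Then $F\in A_8$ has multiplicity $2$ at $q_1$ and $q_2$, and $E$ is the normalization of the curve $F=0$. Apply Lemma 2.1 to $B(\nu)$.

If $F^tG\in B(\nu)$, then $G\in A_{e-8t}$, and $G$ has multiplicity at least $\nu-2t$ at $q_1$ and $q_2$. Hence
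$$G_t\subset L\big((e-8t)D_\infty-\kappa(D_0+D_1)\big)\quad\text{for }\kappa=\max(\nu-2t,0).$$

Now take $\kappa=\max(\nu-2t,1)$ instead. The displayed space then consists of the functions
$$G=\pi^\kappa P(x)+\pi^{\kappa-1}y\,Q(x),\qquad \deg P\le e-8t-2\kappa,\quad\deg Q\le e-8t-2\kappa-2.$$
For these, $F^tG$ lies in $A_e(\nu)$ and has $y$-degree at most $2t+1$. It lies in $A'_e$ when $8t\le e-9$. So for this $\kappa$, and for $t\le t_0$, the displayed space is contained in $G_t$.

The two divisors have degree $n_t$, with $\delta=0$ and $\delta=4$ respectively. Finally let $D_\infty,D_0,D_1$ tend to $2o$. Each displayed space is the product of $L(n_to)$ and a rational function that tends to $1$, so it specializes to $L(n_to)$. ♦

### 3.3. Two Polygons

Put
$$b=6\sqrt2,\qquad a=b-8=0.485\ldots,\qquad\lambda=ab/8=0.514\ldots$$
The identities that make the argument work are
$$\lambda+b=9,\qquad\lambda+a=1.\tag{2}$$
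Define the polygon
$$P(h,v)=\big\{(x,t):\ t\ge0,\ \ a(h-t)\le x\le a(h-t)+\min\{8(h-t),v\}\big\}.$$

Choose real numbers $h_1,h_2$ with $h_1+h_2=(2e-\delta)/8$, and put $v=8h_2+\delta-4\nu$. Then
$$n_t=8(h_1-t)+\min\{8(h_2-t),v\}.\tag{3}$$
Call $h_1$ *general* if neither $a(h_1-t)$ nor $(8-a)(h_1-t)$ is an integer for any $t\in\mathbf Z$. This excludes only countably many values.

**Lemma 3.4:** *Let $h_1$ be general. Let $S_1$ and $S_2$ be the sets of points of $P(h_1,\infty)$ and $P(h_2,v)$ with $t\in\mathbf Z$ and with $x$ in a suitable coset of $\mathbf Z$ (one coset for each polygon). There is an elliptic curve over an extension of $k$ for which the following hold.*

*(a) If $\delta=0$, then $N(W^+,10)\le N(\langle S_1\rangle,9)+N(\langle S_2\rangle,1)$.*

*(b) If $\delta=4$, $h_1\ge h_2\ge t_0$ and $v\ge0$, then $\operatorname{rk}(W^-,10)\ge\operatorname{rk}(\langle S_1^-\rangle,9)+\operatorname{rk}(\langle S_2^-\rangle,1)$, where $S_j^-$ is the part of $S_j$ with $t\le t_0$.*

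**Proof:** Let $K$ be the field of Hahn series over $k$ in a variable $\varpi$, with real exponents. It is algebraically closed and spherically complete, with value group $\mathbf R$ and residue field $k$. Take the Tate curve $E=K^*/\varpi^{\mathbf Z}$ ([FP], §5.1), with $o$ the class of $1$.

A nonzero $f\in L(no)$ has a Laurent expansion $\sum c_iz^i$ on the annulus $0<\operatorname{val}z<1$. The function
$$\varphi(s)=\min_i(\operatorname{val}c_i+is)$$
is concave and piecewise linear. It extends continuously to $[0,1]$, with $\varphi(0)=\varphi(1)$. Its slope drops by at most $n$ in total, since the drops count zeros of $f$. An exponent $i$ attaining the minimum at $s$ lies between the two slopes of $\varphi$ at $s$.

Put $c=1-a/8$, $s_1=c+\epsilon$ and $s_2=\epsilon$, with $\epsilon>0$ small. Put $\Delta=\varphi(s_1)-\varphi(s_2)$. Exponents attaining the minimum satisfy
$$-\frac{\Delta+n\epsilon}{1-c}\le i\le\frac\Delta c\quad\text{at }s_1,\qquad\qquad \frac\Delta c\le i\le n-\frac{\Delta+n\epsilon}{1-c}\quad\text{at }s_2.\tag{4}$$
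The bounds $\Delta/c$ follow from concavity. For the other two, note that $-\Delta$ is the integral of $\varphi'$ over $[s_1,1]\cup[0,\epsilon]$, a set of length $1-c$. In the first case, $\varphi'\le i$ on $[s_1,1]$ and $\varphi'\le i+n$ on $[0,\epsilon]$. In the second case, $\varphi'\ge i-n$ on $[s_1,1]$ and $\varphi'\ge i$ on $[0,\epsilon]$.

Now fix $t$, and put $\tau=h_1-t$ and $\Delta_t=ac\tau$. Give $L(n_to)$ the valuation $\min\{\varphi(s_1)-\Delta_t,\ \varphi(s_2)\}$. For $f$ of nonnegative valuation, let $f^{(1)},f^{(2)}\in k[Z^{\pm1}]$ be the reductions of
$$\varpi^{-\Delta_t}f(\varpi^{s_1}Z)\qquad\text{and}\qquad f(\varpi^{s_2}Z).$$
Since $K$ is spherically complete with value group $\mathbf R$, the space $L(n_to)$ has an orthonormal basis ([BGR], §2.4.4). The pairs $(f^{(1)},f^{(2)})$ coming from such a basis are linearly independent over $k$.

If $f^{(1)}\ne0$ then $\Delta\le\Delta_t$, and if $f^{(2)}\neq0$ then $\Delta\ge\Delta_t$. By (4), for small $\epsilon$ the exponents of $f^{(1)}$ and $f^{(2)}$ therefore lie respectively in
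$$[(a-8)\tau,\ a\tau]\qquad\text{and}\qquad[a\tau,\ n_t+(a-8)\tau].\tag{5}$$
We may drop $\epsilon$ here because the endpoints are not integers.

Under the hypotheses of (b), equation (3) gives $0<8\tau\le n_t$ for $t\le t_0$. The two intervals in (5) then contain exactly $n_t=\dim L(n_to)$ integers in all. So in this case every pair with exponents in (5) occurs as a reduction.

Take nine general points that are units in the coordinates $(Z,U)$ defined by $z=\varpi^{s_1}Z$, $u=\varpi^{ac}U$. Take a tenth such point in the coordinates defined by $z=\varpi^{s_2}Z$, $u=U$. Divide the conditions at the first nine points by $\varpi^{ach_1}=\varpi^{\Delta_t+act}$. The matrix of derivatives of the basis elements $fu^t$ is then integral. Its reduction evaluates $f^{(1)}U^t$ at nine general points and $f^{(2)}U^t$ at one general point, and reduction cannot increase rank.

It remains to identify the exponent sets. Substituting $x=i+8\tau$ in the first interval of (5) gives $P(h_1,\infty)$. Substituting $x=i-a(h_1-h_2)$ in the second gives $P(h_2,v)$, by (3). This proves (a) and (b). ♦

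### 3.4. Counting Columns

Write $\nu=2m+\theta$ with $\theta\in\{0,1\}$. Let $r_1=9$ and $r_2=1$ be the numbers of points attached to the two polygons. Put
$$\sigma=\frac{be}4-18m,\qquad \omega_1=bh_1-9m,\qquad\omega_2=ah_2+v-m=bh_2-9m+\delta-4\theta.$$
Choosing $h_1$ amounts to choosing $\omega_1$ and $\omega_2$ subject to
$$\omega_1+\omega_2=\sigma-4\theta-a\delta/8.\tag{6}$$

**Lemma 3.5:** *(a) For $i\geq 0$, a column of $S_j$ having more than $i$ points lies over the interval*
$$[\lambda i,\ \ \lambda i+\omega_j+r_j(m-i)].$$

*(b) Let $\delta=4$ and $m-1\le t_0\le h_2\le h_1$, and put $\gamma_j=\max\{\lambda,\ a(h_j-t_0)\}$. Let $0\le i<m$, and if $j=2$ assume $v\ge a(i+1)$. Then $S_j^-$ has more than $i$ points over every $x$ in its coset that lies in*
$$[\lambda i+\gamma_j,\ \ \lambda i+\omega_j+r_j(m-i)].$$

**Proof:** The column of $P(h,v)$ over $x$ is given by
$$\max\{0,\ h-x/a\}\le t\le\min\{h-x/b,\ \ h-(x-v)/a\},$$
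and $1/a-1/b=1/\lambda$. By (2), the right endpoint in the statement equals $b(h_1-i)$ for $j=1$, and equals $a(h_2-i)+v$ for $j=2$.

If the column contains more than $i$ integers, each upper bound on $t$ exceeds each lower bound by at least $i$. This gives (a).

For (b), adjoin the upper bound $t_0$. It suffices to show that each upper bound exceeds each lower bound by at least $i+1$, or by at least $i$ when one of the two is $0$ or $t_0$. These requirements read
$$t_0\ge i,\qquad x\ge a(h-t_0+i),\qquad x\ge\lambda(i+1),$$
$$x\le b(h-i),\qquad x\le a(h-i)+v,\qquad v\ge a(i+1).$$
The first three hold by hypothesis, since $a<\lambda$. For $j=1$ the fourth holds by hypothesis and the last two are vacuous. For $j=2$ the last two hold by hypothesis, and they imply the fourth because $8(h_2-i)-v=4\nu-4-8i>0$. ♦

**Proof of (1), and hence of Theorem 3.1:** In Cases 1 and 2 we take $\delta=0$ and combine Lemmas 3.3, 3.4(a), 3.5(a) and 2.3.

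*Case 1: $\sigma<4\theta$.* By (6) we can choose $\omega_1,\omega_2<0$. Then $S_j$ has $\rho_i\le r_j(m-i)$ for $i<m$, and $\rho_i=0$ for $i\ge m$. Hence $N(B(\nu),10)=0$.

*Case 2: $\theta=0$ and $0\le\sigma<1+a$.* Choose $\omega_1<1$ and $\omega_2<a$. For each polygon, the terms in the second sum of Lemma 2.3 are at most $1$, and they vanish for $i>m$. So $S_1$ contributes at most $m+1$.

For $S_2$, the $i$-th term is nonzero only if $[\lambda i,\lambda i+\omega_2]$ meets the coset. The distance from $\lambda$ to $\mathbf Z$ is $a>\omega_2$, so this cannot happen for two consecutive values of $i$. Thus
$$N(B(2m),10)\le m+1+\lceil (m+1)/2\rceil,$$
which is at most $2m$ when $m\ge3$.

When $m=2$, the only degree in this case is $e=17$, for which $\sigma<1$. We then choose $\omega_1<1$ and $\omega_2<0$, and obtain the bound $3\le 2m$.

In the remaining cases we take $\delta=4$ and combine Lemmas 3.3, 3.4(b), 3.5(b) and 2.3. Put
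$$t_0=\lceil h_2\rceil-1\ \ \text{ if }B=A_e,\qquad t_0=\min\{\lceil h_2\rceil-1,\ \lfloor(e-9)/8\rfloor\}\ \ \text{ if }B=A'_e .$$
In each case we will have $\sigma>4\theta$ or $\sigma=4\theta=4$, and also $\omega_2>-\lambda$. We record three consequences.

First, $e\ge8m+1+\theta$, and hence $e\ge 8m+1+4\theta$ if $B=A'_e$. The conditions at $q_1,q_2$ ask the coefficient of $y^j$, for $j<\nu$, to vanish to order $\nu-j$ at $x=0$ and $x=1$. In this range of $e$ they are independent. Therefore
$$\dim B(\nu)-5m(m+1)=\begin{cases}\chi+2m&\text{if }\theta=0,\\ \chi-2m-2&\text{if }\theta=1.\end{cases}\tag{7}$$

Second, $h_2>m-1$, so $t_0\ge m-1$.

Third, since $b^2=72$ and $8/b=a/\lambda$,
$$v=am+\frac a\lambda\,\omega_2+\frac{4a(1-\theta)}b\ \ge\ am+\frac a\lambda\,\omega_2.\tag{8}$$

Suppose now that $\theta=0$ and that $\omega_j\ge\gamma_j$ for $j=1,2$. Then $v\ge am$ by (8), and Lemma 3.5(b) gives $\rho_i\ge r_j(m-i)$ for all $i<m$. The ten points thus impose independent conditions, and (7) gives $N(B(2m),10)=\chi+2m$, as required. In Cases 3 and 4 it therefore suffices to arrange $\omega_j\ge\gamma_j$. Note that $b(h_1-h_2)=\omega_1-\omega_2+4$ when $\theta=0$.

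*Case 3: $\theta=0$, $B=A_e$ and $\sigma\ge1+a$.* Start with $\omega_2=\lambda$. Since $h_2-t_0\le1$, we have $\gamma_2=\lambda$. By (6), $\omega_1\ge3a/2>\lambda$, so $h_1>h_2$. The inequality $\omega_1>a(1+h_1-h_2)$ is equivalent to
$$8\omega_1>a(b+4-\lambda)=a(12\sqrt2-5).$$
This holds because $8\omega_1\ge12a$ and $12\sqrt2<17$. Since $h_1-t_0\le 1+h_1-h_2$, we get $\omega_1>\gamma_1$. These strict inequalities persist when $\omega_2$ is increased slightly so as to make $h_1$ general.

*Case 4: $\theta=0$ and $B=A'_e$.* The hypothesis $\dim A'_e=(e+3)^2/8-2\ge\ell$ gives $e>bm+1$, so $\sigma>2$. Take $\omega_1$ and $\omega_2$ nearly equal. By (6) both exceed $0.87$, and $0<h_1-h_2<1/2$. We have $(h_1+h_2)/2=(e-2)/8$ and $\lfloor(e-9)/8\rfloor\ge(e-13)/8$, so $h_j-t_0\le13/8$. Hence $\gamma_j\le13a/8<0.8<\omega_j$.

*Case 5: $\theta=1$ and $\sigma\ge4$.* Take $h_1$ slightly larger than $h_2$. By (6), both $\omega_j$ exceed $-0.13$. As in Case 4, $h_j-t_0<1.4$, so $\gamma_j<0.7$ and $\omega_j-\gamma_j>-1$. By (8), $v\ge a(m-1)$.

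Lemma 3.5(b) now gives $\rho_i\ge r_j(m-i)-1$ for all $i<m$; for $j=2$ and $i=m-1$ this inequality is trivial. So the rank of the conditions falls short of $5m(m+1)$ by at most $2m$. By (7), $N(B(2m+1),10)\le\chi-2\le g$.

These cases cover all possibilities. ♦

**Remark 3.6:** For $r$ points, the corresponding construction has $b=2\sqrt r$ and $a=b-8$, so it needs $r>16$. The two polygons share the shear $a$, and this forces each of them to account for exactly $r/2$ of the points. Here nine points lie in the first polygon. The second accounts for the remaining point together with the eight points that were collided. Thus 18 is the least number of points the construction can reach, and it does not apply as it stands to odd $r$.
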